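\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Sy{\mathbb{S}}
\newcommand\T{\mathbf{C}}
\newcommand\D{\mathcal{D}}
\newcommand\U{\mathcal{U}}
\newcommand\PP{\mathcal{P}}
\newcommand\eps{\epsilon}
\newcommand\h{\mathrm{h}}
\newcommand\dv{\mathrm{d}}
\newcommand\loc{\mathrm{loc}}
\newcommand\db{\bar\partial}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}

\begin{document}

\title{Unique Continuation in Two-Phase Elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

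\begin{abstract}
We study unique continuation for an elastic body made of two isotropic
materials whose arrangement is merely measurable. We show that it holds for
all arrangements if and only if the two shear moduli coincide. In particular,
and in contrast to scalar elliptic equations, it fails in the plane for
bounded measurable isotropic coefficients of arbitrarily small contrast. For
materials of large contrast we also construct planar vibration modes with
compact support. It follows that the elasticity operator of a periodic
two-phase medium can have eigenvalues. The constructions take place in the
phase space of strain-stress pairs, where relaxation enlarges the two
constitutive laws to a set that is no longer a union of two graphs.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the interior of a solid is inferred from its
response somewhere else. Nondestructive testing, scattering theory and boundary
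control all rely on one principle: an elastic body that is free of body forces
and undeformed in some region is undeformed throughout. For smoothly varying
materials this principle is a theorem. The moduli of a composite, however, jump
across interfaces, and these interfaces may be present on all length scales.

To state the problem, let $\T_1$ and $\T_2$ be two positive definite isotropic
elasticity tensors,
\begin{equation}
    \T_i\xi=\lambda_i(\tr\xi)I+2\mu_i\xi .
\end{equation}
Given a measurable set $E\subset\R^n$, let $\T_E$ equal $\T_2$ on $E$ and $\T_1$
elsewhere. Displacements of frequency $\omega\ge0$ in a body of unit density
obey the Lam\'e system
\begin{equation}\label{eq:lame}
    \Div\big(\T_E\,e(u)\big)+\omega^2u=0,
    \qquad e(u)=\tfrac12(\nabla u+\nabla u^T).
\end{equation}
{\sl Unique continuation} holds in a connected open set if every $H^1_\loc$
solution that vanishes on a nonempty open subset vanishes identically.

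The planar case is of special interest. There, scalar elliptic equations have
the unique continuation property for all bounded measurable coefficients
\cite{BN,Al}. This raises the question of whether the same is true of the planar
Lam\'e system. A second question is whether \eqref{eq:lame} can have a solution
with compact support, that is, whether a composite can vibrate in a bounded
region while its surroundings stay exactly at rest. To our knowledge both
questions have been open for isotropic materials.

We answer them as follows. In every dimension $n\ge2$, the static system has the
unique continuation property for all $E$ if and only if $\mu_1=\mu_2$
(Theorem~\ref{thm:main}). Thus any difference between the shear moduli, however
small, allows a counterexample. In addition, if $n=2$ and $\T_2$ is a small
multiple of $\T_1$, then for every $\omega>0$ there is a bounded set $E$ for
which \eqref{eq:lame} has a nontrivial solution with compact support
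(Theorem~\ref{thm:mode}). Consequently, the spectrum of a periodic isotropic
elastic medium need not be absolutely continuous.

Earlier work on the Lam\'e system has steadily lowered the regularity needed for
unique continuation. The results of Weck \cite{We}, Dehman and Robbiano
\cite{DR} and Alessandrini and Morassi \cite{AM} require derivatives of both
moduli. A Lipschitz shear modulus $\mu$ and a bounded $\lambda$ were shown to
suffice by Escauriaza \cite{Es} in the plane, and by Lin, Nakamura, Uhlmann and
Wang \cite{LNUW} in all dimensions. Davey, Lin and Wang \cite{DLW} treat planar
moduli with $\mu\in W^{2,s}$, $s>4/3$, and $\lambda\in L^\infty$. Our first
result shows that some assumption on $\mu$ beyond ellipticity is necessary. For
periodic media, absolute continuity of the spectrum was obtained by Birman and
Suslina \cite{BS} when the shear modulus is constant; see \cite{Ku} for the
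general problem.

The classical counterexamples are due to Pli\'s \cite{Pl} and Miller \cite{Mi}.
They were refined by Mandache \cite{Ma} and by Filonov \cite{Fi}, who obtained
compactly supported eigenfunctions. They concern anisotropic scalar equations in
dimension at least three. Related examples for planar systems of
Cauchy--Riemann type are given in \cite{Ro}. In these constructions one writes
down a function that passes through modes of higher and higher frequency, and
then fits the coefficients to it. Isotropy obstructs the second step, since it
forces stress and strain to have the same principal axes. With two prescribed
materials there is no continuous parameter left to fit.

We get around this difficulty by means of the phase-space approach of Conti,
M\"uller and Ortiz \cite{CMO}, which builds on the framework of Tartar
\cite{Ta79}. In that approach a material is a set of strain-stress pairs, and
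the set is relaxed under the constraints of compatibility and equilibrium. The
relaxation of a two-well material is found in \cite{CMO} to have interior points
in the linear span of the data. We use the same effect for a union of two linear
laws. Its relaxation is thick enough to contain a field of Pli\'s type, and
convex integration then turns this field into an exact solution.

Several of our tools are known. The laminates are those of Tartar \cite{Ta85}
and Francfort and Murat \cite{FM}. The Baire argument follows \cite{DM,Ki,DS}.
Convex integration was used to produce rough isotropic conductivities, in the
study of higher integrability, in \cite{AFS}. We also recall a similar passage
from anisotropic to scalar coefficients in recent work on the three-dimensional
Calder\'on problem, for which we cannot give a precise reference and on which we
do not rely. Our contribution is to construct relaxed solutions of planar
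elasticity with bounded support and to realize them with two given materials. We
do not address continuous moduli, nor compactly supported modes at small
contrast.

\section{Two-phase materials in phase space}\label{sec:phase}

\subsection{General setting}

Throughout this section $n=2$, $\mu_1\ne\mu_2$, and $\omega\ge0$ is fixed. We
write $\kappa_i=\lambda_i+\mu_i>0$ for the bulk moduli and
$\Sy=\R^{2\times2}_{\rm sym}$. Points and vectors are identified with complex
numbers, and $\partial$, $\db$ are the Wirtinger derivatives. A matrix
$\xi\in\Sy$ is described by its hydrostatic and deviatoric parts
\begin{equation}
    \xi^\h=\tfrac12\tr\xi\in\R,\qquad
    \xi^\dv=\tfrac12(\xi_{11}-\xi_{22})+i\xi_{12}\in\C .
\end{equation}
Then $|\xi|^2=2|\xi^\h|^2+2|\xi^\dv|^2$, $(\T_i\xi)^\h=2\kappa_i\xi^\h$,
$(\T_i\xi)^\dv=2\mu_i\xi^\dv$, and
\begin{equation}\label{eq:complex}
    e(u)^\h=\re\partial u,\qquad e(u)^\dv=\db u,\qquad
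    \Div\sigma=2\db\sigma^\h+2\partial\sigma^\dv .
\end{equation}

\begin{definition}[Balanced pairs]
A pair $(u,\sigma)$ with $u\in H^1_\loc(\Omega;\R^2)$ and
$\sigma\in L^2_\loc(\Omega;\Sy)$ is {\sl balanced} in the open set $\Omega$ if
$\Div\sigma+\omega^2u=0$ in distributions. Its {\sl state} is the field
$z=(e(u),\sigma)$.
\end{definition}

The local material data set is
\begin{equation}
    \D_\loc=\D_1\cup\D_2,\qquad \D_i=\{(\eps,\T_i\eps):\eps\in\Sy\}.
\end{equation}
If the state of a balanced pair lies in $\D_\loc$ almost everywhere, then $u$
solves \eqref{eq:lame} with $E=\{\sigma\ne\T_1e(u)\}$. The span of $\D_\loc$ is
\begin{equation}
    L=\{(\eps,\sigma):\sigma-\T_1\eps\in\PP\},\qquad \PP=(\T_2-\T_1)\Sy .
\end{equation}
If $\kappa_1\neq\kappa_2$ then $\PP=\Sy$. Otherwise $\PP$ is the space of
trace-free matrices.

\subsection{Laminates}

We write $c\odot\nu=\frac12(c\otimes\nu+\nu\otimes c)$. For a unit vector $\nu$
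and $p\in\PP$ we set
\begin{equation}\label{eq:Gamma}
\begin{split}
    \Gamma_\nu p&=\frac{p\nu\cdot\nu}{\kappa_1+\mu_1}\,\nu\odot\nu
    +\frac{p\nu\cdot\nu^\perp}{\mu_1}\,\nu^\perp\odot\nu,\\
    \zeta_\nu(p)&=(\Gamma_\nu p,\ \T_1\Gamma_\nu p-p)\in L .
\end{split}
\end{equation}
Each $\zeta_\nu(p)$ is the amplitude of a wave that can be localized without
leaving $L$.

\begin{lemma}[Localized waves]\label{lem:wave}
Let $p\in\PP$, $|\nu|=1$ and $\chi\in C_c^\infty(\R^2)$. There are smooth balanced
pairs $(v_m,s_m)$, supported in the support of $\chi$ and with states in $L$,
such that
\[
    (e(v_m),s_m)=\chi(x)\cos(m\,x\cdot\nu)\,\zeta_\nu(p)+O(1/m)
\]
uniformly as $m\to\infty$.
\end{lemma}

\begin{proof}
Let $P=\mu_1\Delta+\omega^2$ and $Q=P+\kappa_1\Delta$. Then
$\Div\T_1e(v)+\omega^2v=(P+\kappa_1\nabla\Div)v$, and
$(P+\kappa_1\nabla\Div)(Q-\kappa_1\nabla\Div)=PQ$. Hence for every smooth scalar
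function $\Phi$ the pair
\[
    v=(Q-\kappa_1\nabla\Div)(p\nabla\Phi),\qquad s=\T_1e(v)-(PQ\Phi)\,p
\]
is balanced and has its state in $L$. We take
\[
    \Phi=\frac{\chi(x)\cos(m\,x\cdot\nu)}{\mu_1(\kappa_1+\mu_1)m^4}.
\]
Up to errors of order $1/m$, only the terms with four derivatives on the cosine
contribute to the state. They give $PQ\Phi=\chi\cos(m\,x\cdot\nu)$ and
$e(v)=\chi\cos(m\,x\cdot\nu)\,\Gamma_\nu p$.
\end{proof}

We combine waves in the five directions $\nu_j=e^{i\pi j/5}$, $j=1,\dots,5$. For
$t\in\R^5$ let $\theta_l=\sum_jt_j\nu_j^{2l}$. By discrete Fourier inversion,
$t\mapsto(\theta_0,\theta_1,\theta_2)$ is an isomorphism of $\R^5$ onto
$\R\times\C^2$. We define
\begin{equation}
    Z(\xi,t)=(\xi,\T_2\xi)+\sum_{j=1}^5t_j\zeta_{\nu_j}(p),
    \qquad p=(\T_2-\T_1)\xi ,
\end{equation}
and, for $R>0$,
\begin{equation}
    \U_R=\{Z(\xi,t):\ |\xi|<R,\ \xi^\dv\ne0,\ t_j>0\text{ for all }j,\
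    \theta_0<1\}\subset L .
\end{equation}
To compute $Z$ we note that $p\nu\cdot\nu=p^\h+\re(\bar\nu^2p^\dv)$ and
$p\nu\cdot\nu^\perp=\im(\bar\nu^2p^\dv)$. The matrices $\nu\odot\nu$ and
$\nu^\perp\odot\nu$ have the parts $(1/2,\nu^2/2)$ and $(0,i\nu^2/2)$. Therefore
$(\eps,\sigma)=Z(\xi,t)$ means
\begin{subequations}\label{eq:Z}
\begin{align}
    \sigma-\T_1\eps&=(1-\theta_0)p,\label{eq:Za}\\
    \eps^\h&=\xi^\h+\gamma_1\big(\theta_0p^\h+\re(\bar\theta_1p^\dv)\big),\\
    \eps^\dv&=\xi^\dv+\gamma_1\theta_1p^\h+\gamma_2\theta_0p^\dv
              -\gamma_3\theta_2\overline{p^\dv},
\end{align}
\end{subequations}
where
\[
    \gamma_1=\frac1{2(\kappa_1+\mu_1)},\qquad
    \gamma_2=\frac{\kappa_1+2\mu_1}{4\mu_1(\kappa_1+\mu_1)},\qquad
    \gamma_3=\frac{\kappa_1}{4\mu_1(\kappa_1+\mu_1)} .
\]

\begin{lemma}\label{lem:open}
The set $\U_R$ is bounded and relatively open in $L$. There is $c>0$ such that
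for every $z\in\U_R$ one can find $q\in\PP$ and a unit vector $\nu$ with
\begin{equation}\label{eq:segment}
    z+[-1,1]\,\zeta_\nu(q)\subset\U_R,\qquad
    |\zeta_\nu(q)|\ge c\dist(z,\D_\loc).
\end{equation}
\end{lemma}

\begin{proof}
a) {\sl Openness}. Boundedness is clear. We show that $Z$ is a submersion into
$L$ wherever $\xi^\dv\ne0$ and $\theta_0<1$. By \eqref{eq:Za}, variations of
$\xi$ produce every variation of $\sigma-\T_1\eps$ in $\PP$. Variations of
$\theta_1$ and $\theta_2$ leave this quantity unchanged. Since
$p^\dv=2(\mu_2-\mu_1)\xi^\dv\ne0$, we can use $\theta_1$ to prescribe the
variation of $\eps^\h$, and then $\theta_2$ to prescribe that of $\eps^\dv$.

b) {\sl Segments}. Let $z=Z(\xi,t)$, let $t_j$ be the largest entry of $t$, and
set $\tau=\frac12\min\{t_j,1-\theta_0\}$. Changing $t_j$ by at most $\tau$ gives
the inclusion in \eqref{eq:segment} with $\nu=\nu_j$ and $q=\tau p$. The
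definition of $Z$ gives $\dist(z,\D_2)\le Ct_j|p|$, and \eqref{eq:Za} gives
$\dist(z,\D_1)\le(1-\theta_0)|p|$. Thus $\dist(z,\D_\loc)\le C|q|$. Finally,
$|q|\le C|\zeta_\nu(q)|$ by \eqref{eq:Gamma}.
\end{proof}

\begin{lemma}[An interior isotropic law]\label{lem:center}
There are $\delta>0$ and an isotropic tensor $\T_0$, with moduli
$\kappa_0,\mu_0>0$ and graph contained in $L$, with the following property. Let
$(\eps,\sigma)\in L$ with $\eps^\dv\ne0$, and assume that one of the conditions
\begin{itemize}
\item[A)] $\sigma=\T_0\eps$,
\item[B)] $|\eps^\h|\le|\eps^\dv|$ and $|\sigma-\T_0\eps|\le\delta|\eps^\dv|$
\end{itemize}
holds. Then $(\eps,\sigma)\in\U_R$ for all $R\ge4|\eps|$. If $\T_2=\beta\T_1$
with $0\le\beta\le1/2$, then $\T_0$ is positive definite and continuous in
$\beta$, and $\delta$ can be chosen independently of $\beta$.
\end{lemma}

\begin{proof}
Take $t_j=1/10$ for all $j$, so that $\theta_0=1/2$ and $\theta_1=\theta_2=0$.
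Then \eqref{eq:Z} gives $\eps^\h=m_1\xi^\h$ and $\eps^\dv=m_2\xi^\dv$, with
\[
    m_1=1+\gamma_1(\kappa_2-\kappa_1)>\tfrac12,\qquad
    m_2=1+\gamma_2(\mu_2-\mu_1)>\tfrac12 .
\]
It also gives $\sigma=\T_0\eps$, with the Hashin--Shtrikman moduli
\[
    \kappa_0=\kappa_1+\frac{\kappa_2-\kappa_1}{2m_1},\qquad
    \mu_0=\mu_1+\frac{\mu_2-\mu_1}{2m_2}.
\]
These are positive, even if $\T_2=0$. Since $|\xi|\le2|\eps|$, case A) follows.

The set $\{(\eps,\T_0\eps):|\eps^\h|\le|\eps^\dv|=1\}$ is a compact subset of
$\U_5$. Hence $\U_5$ contains its closed $\delta$-neighborhood in $L$, for some
$\delta>0$. Case B) follows because $s\,\U_5=\U_{5s}$ for $s>0$ and
$5|\eps^\dv|\le4|\eps|$.

For $\T_2=\beta\T_1$, the map $(\xi,t,\beta)\mapsto(Z(\xi,t),\beta)$ is a
submersion for $|\beta|<1$, by the proof of Lemma~\ref{lem:open}. The compactness
argument therefore applies to all $\beta\in[0,1/2]$ at once.
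\end{proof}

\subsection{Exact solutions}

We now show that every continuous field with values in $\U_R$ can be corrected to
a field with values in the data set.

\begin{thm}\label{thm:exact}
Let $\Omega\subset\R^2$ be bounded and open, and let $z_0:\Omega\to\U_R$ be
continuous. There is a pair $(v,s)$, balanced in $\R^2$, such that:
\begin{itemize}
\item[i)] $v\in H^1(\R^2;\R^2)$, the fields $e(v)$ and $s$ are bounded, and $v$,
$e(v)$, $s$ vanish almost everywhere outside $\Omega$.
\item[ii)] $z_0+(e(v),s)\in\D_\loc$ almost everywhere in $\Omega$.
\end{itemize}
Moreover, $\|v\|_{L^2}$ can be taken arbitrarily small.
\end{thm}

\begin{proof}
Let $X_0$ be the set of states $w$ of smooth balanced pairs with compact support
in $\Omega$ such that $z_0+w\in\U_R$ on $\Omega$. This set contains $0$ and is
bounded in $L^\infty$. Its weak closure $X$ in $L^2$ is compact and metrizable in
the weak topology. By the inequalities of Korn and Poincar\'e, every $w\in X$ is
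the state of a balanced pair $(v,s)$ that obeys i). By Rellich's theorem,
$w\mapsto v$ is continuous from $X$ to $L^2$. We set
\[
    J(w)=\int_\Omega\dist^2(z_0+w,\D_\loc)\,dx .
\]

a) {\sl Perturbation}. We claim that for each $w\in X_0$ there are $w_m\in X_0$
with
\begin{equation}\label{eq:gain}
    w_m\rightharpoonup w,\qquad
    \liminf_{m\to\infty}\|w_m-w\|_{L^2}^2\ge\frac{c^2}{32}J(w).
\end{equation}
Write $z=z_0+w$ and $d=\dist(z,\D_\loc)$. At a point $x_0$ with $d(x_0)>0$, let
$\zeta$ be the direction that Lemma~\ref{lem:open} assigns to $z(x_0)$. On every
sufficiently small closed disc $B$ centered at $x_0$ we have $d\le2d(x_0)$, and
$z(B)+[-1,1]\zeta$ is a compact subset of $\U_R$. By Vitali's theorem, finitely
many disjoint discs $B_i\subset\Omega$ of this kind carry at least half of
$\int d^2\,dx$.

In each $B_i$ we add to $w$ the wave of Lemma~\ref{lem:wave}, with amplitude
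$\zeta_i$ and a cutoff such that $0\le\chi_i\le1$ and $\int\chi_i^2\ge|B_i|/2$.
For large $m$ the resulting field $w_m$ belongs to $X_0$. It converges weakly to
$w$, and
\[
    \lim_{m\to\infty}\|w_m-w\|^2_{L^2}\ge\frac14\sum_i|\zeta_i|^2|B_i|
    \ge\frac{c^2}{16}\sum_i\int_{B_i}d^2\,dx .
\]
This proves \eqref{eq:gain}.

b) {\sl Conclusion}. The $L^2$ norm is lower semicontinuous on $X$. By Baire's
theorem its points of continuity are dense. Let $w$ be such a point. Every
sequence in $X$ that converges weakly to $w$ then converges strongly. Choose
$w^k\in X_0$ with $w^k\rightharpoonup w$. By \eqref{eq:gain} and a diagonal
argument there are $\tilde w^k\in X_0$ with $\tilde w^k\rightharpoonup w$ and
$\|\tilde w^k-w^k\|_{L^2}^2\ge c^2J(w^k)/64$. Both sequences converge strongly to
$w$, so that $J(w)=\lim J(w^k)=0$. This is ii). Taking $w$ close to $0$ in $X$
makes $\|v\|_{L^2}$ small.
\end{proof}

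\section{Unique continuation for the static problem}\label{sec:static}

\subsection{The role of the shear modulus}

In this section $\omega=0$. The following theorem identifies the pairs of
materials for which unique continuation holds regardless of the geometry.

\begin{thm}\label{thm:main}
Let $n\ge2$, and let $\T_1$, $\T_2$ be positive definite and isotropic.
\begin{itemize}
\item[i)] If $\mu_1=\mu_2$, then $\Div(\T_Ee(u))=0$ has the unique continuation
property for every measurable $E$, in every connected open set.
\item[ii)] If $\mu_1\ne\mu_2$, let $r=(x_1^2+x_2^2)^{1/2}$. There are a
measurable set $E\subset\{r<2\}$ and a nonzero field
$u\in H^1_\loc(\{r>1\};\R^n)$ with bounded strain such that
\[
    \Div(\T_Ee(u))=0\quad\text{in }\{r>1\},\qquad u=0\quad\text{in }\{r>2\}.
\]
\end{itemize}
\end{thm}

\begin{proof}
Assertion i) is contained in \cite{LNUW}, and we recall the short argument for
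constant $\mu$. The system reads $\mu\Delta u+\nabla((\lambda+\mu)\Div u)=0$.
Taking the divergence shows that $(\lambda+2\mu)\Div u$ is harmonic. If $u$
vanishes on an open set, it follows that $\Div u=0$ everywhere. Then $u$ is
harmonic, hence zero.

For $n=2$, assertion ii) is proved at the end of Section~\ref{sec:cascade}. For
$n\ge3$ we have $\lambda_i+\mu_i>0$, so the planar result applies to the same
Lam\'e constants. We extend the planar solution as a plane strain, independent of
$x_3,\dots,x_n$.
\end{proof}

\begin{example}[Two viscous fluids]
Unique continuation also fails for the planar Stokes system with any two
viscosities $\mu_1'\ne\mu_2'$. Choose $\kappa>\max\{\mu_1',\mu_2'\}$ and apply
ii) with $\kappa_1=\kappa_2=\kappa$ and $1/\mu_i=1/\mu_i'-1/\kappa$. The stress
$\sigma$ is divergence free and vanishes for $r>2$. Hence
$\sigma=\cof\nabla^2\Psi$ in $\{r>1\}$, with $\Psi=0$ for $r>2$. The velocity
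$u'=u-\nabla\Psi/(2\kappa)$ obeys $\Div u'=0$, and
$\sigma^\dv=2\mu_i'e(u')^\dv$ in phase $i$. It is therefore a Stokes flow with
pressure $-\sigma^\h$. If $u'$ vanished identically, then so would $\sigma^\dv$,
then $\sigma^\h$ by equilibrium, and finally $u$.
\end{example}

\subsection{A relaxed solution with bounded support}\label{sec:cascade}

From now on $n=2$ and $\mu_1\ne\mu_2$. We generate balanced pairs from a complex
potential $F\in C^2$ by setting
\begin{equation}\label{eq:potential}
\begin{gathered}
    u_F=\db\Big(\frac{\re F}{\kappa_0+\mu_0}+\frac{i\im F}{\mu_0}\Big),\\
    \sigma_F^\h=\frac{2\kappa_0}{\kappa_0+\mu_0}\,\partial\db\re F,\qquad
    \sigma_F^\dv=-\frac{2\kappa_0}{\kappa_0+\mu_0}\,\db^2\re F .
\end{gathered}
\end{equation}
Let $\eps_F=e(u_F)$ and $\gamma=\kappa_0/(2\mu_0(\kappa_0+\mu_0))$. From
\eqref{eq:complex} we obtain $\Div\sigma_F=0$ and
\begin{equation}\label{eq:fields}
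\begin{aligned}
    \eps_F^\h&=\frac{\re\partial\db F}{\kappa_0+\mu_0},
    &\eps_F^\dv&=\Big(\frac1{\mu_0}-\gamma\Big)\db^2F
                 -\gamma\,\overline{\partial^2F},\\
    (\sigma_F-\T_0\eps_F)^\h&=0,
    &(\sigma_F-\T_0\eps_F)^\dv&=-2\db^2F .
\end{aligned}
\end{equation}
In particular $(\eps_F,\sigma_F)\in L$, and condition A) of
Lemma~\ref{lem:center} holds where $\db^2F=0$. Furthermore, there is $\eta>0$,
depending only on $\delta$ and on upper and lower bounds for $\T_0$, such that
\begin{equation}\label{eq:eta}
    |\db^2F|+|\partial\db F|\le\eta\,|\partial^2F|
\end{equation}
implies
\begin{equation}\label{eq:margin}
    |\eps_F^\dv|\ge\frac\gamma2|\partial^2F|,\qquad
    |\eps_F^\h|\le\frac12|\eps_F^\dv|,\qquad
    |\sigma_F-\T_0\eps_F|\le\frac\delta2|\eps_F^\dv| .
\end{equation}

It remains to find a potential with bounded support that satisfies, at each
point, either $\db^2F=0$ or \eqref{eq:eta}. Let $\rho=|x|^2$. For $g=g(\rho)$ we
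have
\begin{equation}\label{eq:derivs}
\begin{split}
    \db^2(gx^{-k})&=x^{2-k}g'',\\
    \partial\db(gx^{-k})&=x^{-k}\big(\rho g''+(1-k)g'\big),\\
    \partial^2(gx^{-k})&=x^{-k-2}\big(\rho^2g''-2k\rho g'+k(k+1)g\big).
\end{split}
\end{equation}
Amplitudes that are affine in $\rho$ thus give exact solutions for $\T_0$. With
such amplitudes a mode can be overtaken, as $\rho$ grows, by a mode of higher
order. For harmonic functions this is impossible, and here elasticity departs
from the scalar theory.

Fix a smooth nondecreasing function $\varphi$ with $\varphi=0$ on
$(-\infty,\frac1{20}]$, $\varphi(s)=s$ on $[\frac1{10},\frac9{10}]$ and
$\varphi=1$ on $[\frac{19}{20},\infty)$. Let $N$ be a large integer,
$\rho_0\in[1,7]$ and $a_0\in\C\setminus\{0\}$. We define
\begin{equation}
    k_0=N^3,\quad k_{j+1}=k_j+\lfloor k_j/N\rfloor,\quad
    \ell_j=N/k_j,\quad \rho_{j+1}=(1+\ell_j)\rho_j ,
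\end{equation}
and $\rho_\infty=\lim\rho_j$. Let $F_j=a_jx^{-k_j}$ and
\[
    w_j(\rho)=|\partial^2F_j|=|a_j|\,k_j(k_j+1)\rho^{-k_j/2-1},
    \qquad W_j=w_j(\rho_j),
\]
where $a_{j+1}>0$ is determined by $w_{j+1}(\rho_j)=W_j$. On the annulus
$A_j=\{\rho_j\le\rho\le\rho_{j+1}\}$ we set
\begin{equation}\label{eq:F}
    F=(1-\varphi(s))F_j+\varphi(s)F_{j+1},\qquad
    s=\frac{\rho-\rho_j}{\rho_{j+1}-\rho_j},
\end{equation}
and we set $F=0$ for $\rho\ge\rho_\infty$. We denote by $M_j$ the middle part
$\{\frac1{10}<s<\frac9{10}\}$ of $A_j$.

\begin{lemma}[Cascade of modes]\label{lem:cascade}
Let $\eta>0$. If $N$ is sufficiently large, depending only on $\eta$, then:
\begin{itemize}
\item[i)] $\rho_\infty\le2\rho_0$, $W_{j+1}\le e^{-N/4}W_j$, and
$|F|+|\nabla F|+|\nabla^2F|\le CW_j$ on $A_j$. The function $F$ is $C^2$ for
$\rho\ge\rho_0$ and smooth for $\rho<\rho_\infty$.
\item[ii)] $\db^2F=0$ on $M_j$.
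\item[iii)] On $A_j\setminus M_j$, \eqref{eq:eta} holds and
$|\partial^2F|\ge\frac13e^{-N/2-1}W_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion ii) follows from \eqref{eq:derivs}. Since $(k_{j+1}-k_j)\ell_j\le1$,
$k_j\ell_j=N$ and $\ell_j\le1$, we have
\begin{equation}\label{eq:weights}
    e^{-1/2}w_j\le w_{j+1}\le w_j,\qquad e^{-N/2-1}W_j\le w_j\le W_j
    \qquad\text{on }A_j .
\end{equation}
The amplitudes $g=\varphi(s)$ and $g=1-\varphi(s)$ obey $|\rho g'|\le Ck_j/N$ and
$|\rho^2g''|\le Ck_j^2/N^2$, with $C$ depending only on $\varphi$. Thus
\eqref{eq:derivs} gives
\begin{equation}\label{eq:error}
    |\db^2F|+|\partial\db F|
    +\big|\partial^2F-(1-\varphi)\partial^2F_j-\varphi\,\partial^2F_{j+1}\big|
    \le\frac CNw_j .
\end{equation}
On $A_j\setminus M_j$ one of the two amplitudes is at least $9/10$. By
\eqref{eq:weights},
\[
    \big|(1-\varphi)\partial^2F_j+\varphi\,\partial^2F_{j+1}\big|
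    \ge\Big(\frac9{10}e^{-1/2}-\frac1{10}\Big)w_j\ge\frac25w_j
\]
there. For large $N$ we obtain $|\partial^2F|\ge w_j/3$, and iii) follows.

To prove i), we note that $k_{j+1}\ge(1+\frac1{2N})k_j$. Hence
$\sum\ell_j\le(2N+1)/N^2$, and $\rho_\infty\le2\rho_0$ for large $N$. Using
$\log(1+\ell_j)\ge\ell_j/2$ we find
\[
    W_{j+1}=(1+\ell_j)^{-k_{j+1}/2-1}W_j\le e^{-N/4}W_j .
\]
The bound on $\nabla^2F$ follows from \eqref{eq:error}, and those on $F$ and
$\nabla F$ from \eqref{eq:F}. Near the circle $\rho=\rho_j$ we have $F=F_j$, so
$F$ is smooth for $\rho<\rho_\infty$. Since $W_j\to0$, it is $C^2$ across
$\rho=\rho_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}\,ii) for $n=2$]
Let $F$ be given by Lemma~\ref{lem:cascade}, with $\rho_0=a_0=1$ and $\eta$ as in
\eqref{eq:eta}. The pair $(u_F,\sigma_F)$ is balanced in $\{\rho>1\}$, and its
state $z_0$ is bounded and continuous. Consider the open set
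\[
    \Omega=\{1<\rho<\rho_\infty,\ \eps_F^\dv\ne0\}.
\]
By \eqref{eq:margin}, $\eps_F^\dv$ has no zeros in $A_j\setminus M_j$. On the
connected set $M_j$ it is real analytic, and it is nonzero near $\partial M_j$.
Hence $\Omega$ has full measure in $\{1<\rho<\rho_\infty\}$.

Condition A) holds on $M_j$ and condition B) on $A_j\setminus M_j$. By
Lemma~\ref{lem:center}, $z_0$ maps $\Omega$ into $\U_R$ for some $R$. Let $(v,s)$
be given by Theorem~\ref{thm:exact}, with $\|v\|_{L^2}<\|u_F\|_{L^2(\Omega)}$.
Then $u=u_F+v$ is nonzero. The pair $(u,\sigma_F+s)$ is balanced in $\{\rho>1\}$,
vanishes for $\rho>2$, and has its state in $\D_\loc$ almost everywhere.
\end{proof}

\section{Vibration modes with compact support}\label{sec:modes}

A static solution in the whole plane cannot have compact support, since its
energy would vanish. At positive frequency, the load that drives the solution of
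Theorem~\ref{thm:main} can be supplied by the inertia of a soft core.

\begin{thm}\label{thm:mode}
Let $n=2$ and let $\T_1$ be positive definite and isotropic. There is
$\beta_0>0$ such that the following holds for $\T_2=\beta\T_1$,
$0<\beta<\beta_0$. For every $\omega>0$ there are a bounded measurable set $E$
and a nonzero $u\in H^1(\R^2;\R^2)$ with compact support that solves
\eqref{eq:lame} in $\R^2$.
\end{thm}

Let $H_E$ be the self-adjoint operator on $L^2(\R^2;\R^2)$ defined by the form
$\int\T_Ee(u)\cdot e(u)\,dx$ on $H^1$.

\begin{cor}[Periodic media]
For the materials of Theorem~\ref{thm:mode} there is a doubly periodic set $E$
such that $H_E$ has an eigenvalue of infinite multiplicity.
\end{cor}

\begin{proof}
Choose an open square that contains the set and the support given by
Theorem~\ref{thm:mode}, and repeat it periodically. The translates of $u$ are
eigenfunctions with disjoint supports.
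\end{proof}

For the proof of the theorem we use polar coordinates $(r,\vartheta)$. A vector
field has {\sl order} $k$ and {\sl amplitude} $Y(r)\in\C^2$ if its polar
components are $\re(Y(r)e^{ik\vartheta})$. For instance, $u_F$ has order $k$ if
$F=g(\rho)x^{\pm k}$. For a constant isotropic tensor $\T$ with moduli
$\kappa,\mu$, the operator $u\mapsto\Div\T e(u)$ preserves the order. It acts on
amplitudes by
\begin{equation}\label{eq:ode}
    Y\mapsto\operatorname{diag}(\kappa+\mu,\mu)\,Y''
    +r^{-1}G_1(k)Y'+r^{-2}G_2(k)Y ,
\end{equation}
where $G_l$ is a matrix polynomial of degree at most $l$ in $k$ and is linear in
$(\kappa,\mu)$.

\begin{lemma}[A local inverse of the divergence]\label{lem:div}
Let $f$ be a smooth field of order $k\ge2$ and amplitude $Y$ on an annulus
contained in $\{1\le r\le4\}$. Define the symmetric tensor field $S=S[f]$ by
\begin{gather*}
    S_{r\vartheta}=\frac{r(f_\vartheta+\partial_\vartheta f_r)}{1-k^2},\qquad
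    S_{rr}=\frac{\partial_\vartheta S_{r\vartheta}}{k^2},\\
    S_{\vartheta\vartheta}=\partial_r(rS_{rr})
    +\partial_\vartheta S_{r\vartheta}-rf_r .
\end{gather*}
Then $\Div S=f$ and $|S|\le C(|Y|+k^{-1}|Y'|)$, with $C$ independent of $k$.
\end{lemma}

\begin{proof}
The bound is immediate. The radial component obeys
$r(\Div S)_r=\partial_r(rS_{rr})+\partial_\vartheta S_{r\vartheta}
-S_{\vartheta\vartheta}=rf_r$. Since
$\partial_\vartheta S_{rr}=-S_{r\vartheta}$, we also have
\[
    r(\Div S)_\vartheta=r\partial_rS_{r\vartheta}+2S_{r\vartheta}
    +\partial_\vartheta S_{\vartheta\vartheta}
    =(1-k^2)S_{r\vartheta}-r\partial_\vartheta f_r=rf_\vartheta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mode}]
By a dilation it suffices to find a solution for one value of $\omega>0$. Let
$0<\beta\le1/2$, so that $L=\Sy\times\Sy$. By Lemma~\ref{lem:center}, the numbers
$\delta$ and $\eta$ and the bounds on $\T_0$ do not depend on $\beta$. We fix a
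large $N$, depending only on $\eta$, and write $k=k_0=N^3$. Positive constants
$c_N$, $C_N$ may depend on $N$ and $\T_1$, but not on $\beta$ or $j$.

a) {\sl The core}. Let $B$ be the unit disc, and let $\T$ equal $\T_2$ in $B$ and
$\T_0$ outside. We minimize $\int_{\R^2}\T e(u)\cdot e(u)\,dx$ among fields
$u\in H^1_\loc(\R^2;\R^2)$ of order $k$ with $\nabla u\in L^2$ and
$\|u\|_{L^2(B)}=1$. The Cartesian components of such fields have angular
frequencies $k\pm1$, so that $\|u/r\|_{L^2}\le\|\nabla u\|_{L^2}$. They can
therefore be cut off at infinity, and they obey Korn's inequality
$\|\nabla u\|^2_{L^2}\le2\|e(u)\|^2_{L^2}$. By Rellich's theorem a minimizer $u_*$
exists. We denote the minimum by $\omega^2$. A competitor supported in $B$ shows
that
\begin{equation}\label{eq:omega}
    0<\omega^2\le C_N\beta .
\end{equation}
Fields of different orders are orthogonal for both quadratic forms. Hence
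\begin{equation}\label{eq:core}
    \Div(\T e(u_*))+\omega^2\mathbf 1_Bu_*=0\quad\text{in }\R^2 .
\end{equation}

By \eqref{eq:ode}, the solutions of order $k$ of $\Div\T_0e(u)=0$ in $\{r>1\}$
form a real space of dimension eight. By \eqref{eq:fields}, this space contains
$u_F$ for all $F$ in the complex span of $x^{\pm k}$ and $\rho x^{\pm k}$. The map
$F\mapsto u_F$ is injective on this span, because $F\mapsto\partial^2F$ is. We
thus obtain all solutions. Since $\nabla u_*\in L^2$,
\[
    u_*=u_F\quad\text{in }\{r>1\},\qquad F=(a+b\rho)x^{-k},\quad a,b\in\C .
\]
If $a=b=0$, then the displacement and the traction of $u_*$ vanish on
$\partial B$. Uniqueness for ordinary differential equations then gives $u_*=0$,
which is impossible. After multiplying $u_*$ by a constant we may assume
$|a|+|b|=1$.

b) {\sl Attaching the cascade}. The zero of $a+b\rho$, if there is one, has
distance at least $1$ from one of the intervals $[2,3]$ and $[6,7]$. Call this
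interval $[\rho_0-1,\rho_0]$. On it $|a+b\rho|\ge|b|$, and hence also
$|a+b\rho|\ge1/9$. Let $m(\rho)$ be a smooth nondecreasing function, depending
only on $\rho_0$, that equals $\rho$ for $\rho\le\rho_0-1$ and equals
$\rho_0-\frac12$ near $\rho_0$. We redefine
\[
    F=g\,x^{-k},\quad g=a+b\,m(\rho),\qquad
    \text{on }A_{-1}=\{1\le\rho\le\rho_0\}.
\]
For $\rho\ge\rho_0$ we continue $F$ by \eqref{eq:F}, with $a_0=g(\rho_0)$. We set
$M_{-1}=\{1\le\rho<\rho_0-1\}$, $W_{-1}=1$ and $k_{-1}=k$.

On $M_{-1}$ we still have $u_F=u_*$. On $A_{-1}\setminus M_{-1}$ we have
$|g|\ge1/9$ and $|g'|+|g''|\le C|g|$, with an absolute constant $C$. By
\eqref{eq:derivs}, inequality \eqref{eq:eta} holds there if $N$ is large, and
$|\partial^2F|\ge c_N$. Together with Lemma~\ref{lem:cascade}, this shows that for
all $j\ge-1$
\begin{equation}\label{eq:static}
\begin{aligned}
    &\sigma_F=\T_0\eps_F&&\text{on }M_j,\\
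    &\text{\eqref{eq:margin} holds and }|\eps_F^\dv|\ge c_NW_j
    &&\text{on }A_j\setminus M_j .
\end{aligned}
\end{equation}

c) {\sl Inertia outside the core}. By \eqref{eq:omega} we may assume
$\omega\le1$. On $A_j$ the field $u_F$ is a sum of at most two fields, of orders
$k_j$ and $k_{j+1}\le2k_j$. Solving one ordinary differential equation for each
order, we find $v_j$ such that
\[
    \Div\T_0e(v_j)+\omega^2v_j=-\omega^2u_F\quad\text{in }A_j ,
\]
and such that $v_j$ and $\nabla v_j$ vanish on the inner circle of $A_j$.

To estimate $v_j$ we use the variable $y=k_jr$, which ranges over an interval of
length at most $C_N$. We have $1\le r\le4$, since $\rho_\infty\le14$. After
division by $k_j^2$, the coefficients of \eqref{eq:ode} in this variable and their
derivatives are bounded uniformly in $j$ and $\beta$. The leading coefficient is
constant and uniformly invertible. By \eqref{eq:potential} and the definition of
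$F$, the amplitudes of $u_F$ and their first $y$-derivatives are bounded by
$C_NW_j/k_j$. Gronwall's lemma and one differentiation of the equation now show
that the amplitudes $Y$ of $v_j$ obey
\begin{equation}\label{eq:gronwall}
    |\partial_y^lY|\le C_N\,\omega^2\,W_j\,k_j^{-3},\qquad l=0,1,2,3 .
\end{equation}

Let $\chi_j$ be a smooth radial cutoff on $A_j$ that equals $1$ on $M_j$ and
vanishes near $\partial A_j\setminus\partial B$. We choose it with
$y$-derivatives up to order three bounded by $C_N$. On
$\{1\le\rho<\rho_\infty\}$ we define
\begin{align*}
    \tilde v&=\sum_{j\ge-1}\chi_jv_j,
    &f&=\Div\T_0e(\tilde v)+\omega^2(u_F+\tilde v),\\
    u_0&=u_F+\tilde v,
    &\sigma_0&=\sigma_F+\T_0e(\tilde v)-S[f].
\end{align*}
Here $f$ is a locally finite sum of smooth fields of orders $k_j$, and $S$ is
applied to each term. By Lemma~\ref{lem:div}, $\Div\sigma_0+\omega^2u_0=0$. On
$M_j$ we have $f=0$ and hence $S[f]=0$, so that
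\begin{equation}\label{eq:exactzone}
    \sigma_0=\T_0e(u_0)\quad\text{on }M_j .
\end{equation}
By \eqref{eq:gronwall}, the amplitudes of $f$ and their first $y$-derivatives are
bounded by $C_N\omega^2W_j/k_j$ on $A_j$. Therefore
\begin{equation}\label{eq:small}
    |\tilde v|+|\nabla\tilde v|+|\sigma_0-\sigma_F|\le C_N\,\omega^2W_j
    \quad\text{on }A_j .
\end{equation}
We compare \eqref{eq:small} with \eqref{eq:static} and use \eqref{eq:omega}. If
$\beta$ is small enough, then on all the sets $A_j\setminus M_j$ we have
$e(u_0)^\dv\ne0$, and the state $z_0=(e(u_0),\sigma_0)$ satisfies condition B).
This fixes $\beta_0$.

d) {\sl Conclusion}. We extend $(u_0,\sigma_0)$ by $(u_*,\T_2e(u_*))$ in $B$ and
by zero for $\rho\ge\rho_\infty$. Displacement and traction are continuous across
$\partial B$, by \eqref{eq:core} and the initial conditions for $v_{-1}$. By
\eqref{eq:small} and Lemma~\ref{lem:cascade}, the fields $u_0$, $\nabla u_0$ and
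$\sigma_0$ tend to zero uniformly as $\rho\uparrow\rho_\infty$. Hence
$u_0\in H^1(\R^2;\R^2)$, and the pair is balanced in $\R^2$ at frequency
$\omega$.

By \eqref{eq:exactzone}, $u_0$ solves an elliptic system with constant
coefficients in the interior of $M_j$, and is real analytic there. Since
$e(u_0)^\dv\neq0$ near the outer circle of $M_j$, the open set
\[
    \Omega=\{1<\rho<\rho_\infty,\ e(u_0)^\dv\ne0\}
\]
has full measure in $\{1<\rho<\rho_\infty\}$. On $\Omega$ the state $z_0$ is
bounded and continuous, and it satisfies A) or B) at each point. By
Lemma~\ref{lem:center} it takes values in some $\U_R$. Almost everywhere outside
$\Omega$ it already lies in $\D_\loc$.

We add the pair $(v,s)$ given by Theorem~\ref{thm:exact}. The result is a
balanced pair with compact support whose state lies in $\D_\loc$ almost
everywhere. Its displacement equals $u_*\ne0$ in $B$, and the associated set $E$
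is contained in $\{\rho\le\rho_\infty\}$ up to a null set.
\end{proof}

\end{document}
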